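# Sharp weak-type constants for Volterra operators, triangular truncation and the operator absolute value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best constant in Krein's weak-type inequality for Volterra operators. It equals π/2. The same constant is optimal in the weak type (1,1) inequality for the noncommutative Hilbert transform, so Davis's scalar constant 1.3468… fails for matrix-valued functions. It is also optimal in the weak-type Lipschitz estimate for the absolute value of self-adjoint operators. In contrast, triangular truncation and the noncommutative Riesz projection have weak type (1,1) constant exactly 1. For triangular truncation we find the sharp bound for each singular value at each rank.

## 1. Introduction

For an operator $x$ affiliated with a von Neumann algebra with trace $\tau$, put
$$n(x)=\tau\big(1_{[1,\infty)}(|x|)\big),\qquad \|x\|_{1,\infty}=\sup_{\lambda>0}\lambda\, n(x/\lambda).$$
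For a compact operator with singular values $s_1\ge s_2\ge\cdots$, this is $\|x\|_{1,\infty}=\sup_k k\,s_k(x)$. The Schatten classes are denoted by $S_p$. A *Volterra operator* is a compact operator with spectrum $\{0\}$. We write $\mathcal T Z$ for the upper triangular part of a matrix $Z$, diagonal included.

Let $\mathcal A$ be a finite maximal subdiagonal algebra of $(\mathcal M,\tau)$ in the sense of Arveson [Ar]. Its trace-preserving expectation $\Phi$ onto $\mathcal A\cap\mathcal A^*$ is multiplicative on $\mathcal A$. The main examples are the upper triangular matrices and $H^\infty(\mathbb T;M_n)$. Every $u\in\mathcal A+\mathcal A^*$ is uniquely $u=a+d+b^*$, where $a,b\in\mathcal A\cap\ker\Phi$ and $d=\Phi(u)$. The Hilbert transform and the Riesz projection are
$$\tilde u=-i(a-b^*),\qquad \mathcal Ru=a+d .$$
Both extend continuously from $L_1(\mathcal M)$ to the topology of convergence in measure [Ra].

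### Previous results

* **Scalar functions.** Davis [Dv] found the best weak type (1,1) constant of the Hilbert transform. It is $K_D=\pi^2/(8G)=1.3468\ldots$, where $G$ is Catalan's constant. Osękowski [Os] extended this to Hilbert-space-valued functions and showed that the Riesz projection has constant 1 there.
* **Operators, $1<p<\infty$.** Long [Lo] recently proved that the sharp constants are the scalar ones. They are $\cot(\pi/2p^*)$, with $p^*=\max(p,p/(p-1))$, for Volterra operators and the Schatten-valued Hilbert transform, and $1/\sin(\pi/p)$ for the Riesz projection. His theorems do not cover $p=1$.
* **Operators, $p=1$.** The inequality $\|\operatorname{Re}A\|_{1,\infty}\le C\|\operatorname{Im}A\|_1$ for Volterra operators goes back to Krein [GK, Theorem IV.8.2]. It is quoted in [CPSZ] with $C=4e/\pi$; the classical methods also give somewhat smaller non-sharp values. It implies the weak type of $\mathcal T$ (see [AP, §8]). Randrianantoanina [Ra] proved the weak type inequalities in subdiagonal algebras, with non-sharp constants.
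* **The absolute value.** Davies [Da] proved that $A\mapsto|A|$ is Lipschitz in $S_p$ for $1<p<\infty$. Caspers, Potapov, Sukochev and Zanin [CPSZ] proved the weak-type endpoint with constant $34+2560e/\pi$.

To my knowledge, none of these noncommutative endpoint constants had been determined.

### New results

**Theorem A.** *The following inequalities hold.*

1. *If $A$ is a Volterra operator with $\operatorname{Im}A\in S_1$, then $\|\operatorname{Re}A\|_{1,\infty}\le\frac\pi2\|\operatorname{Im}A\|_1$.*
2. *For every finite maximal subdiagonal algebra and every $u\in L_1(\mathcal M)$, we have $\|\tilde u\|_{1,\infty}\le\frac\pi2\|u\|_1$.*
3. *If $A,B$ are bounded self-adjoint operators with $A-B\in S_1$, then $\big\||A|-|B|\big\|_{1,\infty}\le\frac\pi2\|A-B\|_1$.*

*In each case $\pi/2$ is best possible. In (2) it is already best possible for matrix-valued trigonometric polynomials of unrestricted matrix size.*

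**Theorem B.**

1. *For every finite maximal subdiagonal algebra, $1\le p\le2$ and $\lambda>0$, we have $\lambda^p\,n(\mathcal Ru/\lambda)\le\|u\|_p^p$.*
2. *If $Z\in S_1(\ell^2)$ has rank at most $r$, where $1\le r\le\infty$, then*
$$s_k(\mathcal TZ)\le\frac{\|Z\|_1}{\max(k,\,2k-r)}\qquad(k\ge1).$$
3. *If $A,B$ are bounded and self-adjoint, then $\|A_+-B_+\|_{1,\infty}\le\|A-B\|_1$.*

*All constants are optimal. In (2), equality is attained for every $k$ and $r$.*

Combining one of our lemmas with Long's results also gives the best constant in Davies's theorem. This is the only place where [Lo] is used.

**Corollary C.** *For $1<p<\infty$ and bounded self-adjoint $A,B$,*
$$\big\||A|-|B|\big\|_p\le\cot\frac{\pi}{2p^*}\,\|A-B\|_p,\qquad \|A_+-B_+\|_p\le\frac{\|A-B\|_p}{\sin(\pi/p)} .$$
*Both constants are optimal.*

### Method and credit

Kupin and Vasyunin [KV] study a dissipative triangular operator by factoring its kernel as $c(x)c(s)^*$ and moving the resolvent to the coefficient space. There it is governed by a Cauchy problem, whose solution gives the characteristic function. They then read spectral information from the determinant of that function, written in terms of a positive measure on the line. Their goal is similarity to a normal operator. We use the same scheme to count eigenvalues: the determinant in §2, and the Cauchy problem in §5.2.

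Several other ingredients are borrowed.

* Comparing $X+iY$ with the dissipative operator $X+i|Y|$ is classical; see [MS].
* Averaging over a Cauchy-distributed coupling constant is a standard device in spectral theory.
* The constant $\pi/2$, with the disc as extremal domain, occurs in Tomaszewski's scalar inequality for $|u+i\tilde u|$ [To].
* Section 5 adapts the classical outer-function test and the Riccati (Prüfer) method of oscillation theory.

The main new step is Lemma 5.

## 2. A determinant inequality

Let $\mathcal M$ have a faithful normal finite trace $\tau$, not necessarily normalized. Let $\Delta(x)=\exp\tau(\log|x|)$ be the Fuglede–Kadison determinant [FuK]. For matrices, $\Delta(x)=|\det x|$. We use the following standard facts.

* $\Delta$ is multiplicative and $\Delta(x^*)=\Delta(x)$.
* Along a smooth path of invertible elements, $(\log\Delta(x))'=\operatorname{Re}\tau(x^{-1}x')$.
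* $\tau(x)/\tau(1)$ lies in the convex hull of the spectrum of $x$.
* If $\|c\|\le1$ and $f$ is continuous and increasing on $[0,\infty)$ with $f(0)=0$, then $\tau f(|cxc|)\le\tau f(|x|)$ [FK].

**Theorem 1.** *For every $A=X+iY\in\mathcal M$, with $X,Y$ self-adjoint,*
$$n(X)+\frac12\int_0^1\log\Delta(1-t^2A^2)\,(1+t^{-2})\,dt\ \le\ \frac\pi2\|Y\|_1 .\tag{1}$$

The integrand is bounded near $0$ and bounded above on $(0,1]$, so the integral is well defined.

### 2.1. Comparison with a dissipative operator

**Lemma 2.** *Let $X_0,Y$ be self-adjoint. If $P$ is positive and invertible and $-P\le Y\le P$, then $\Delta(X_0+iY)\le\Delta(X_0+iP)$.*

*Proof.* Multiplying on both sides by $P^{-1/2}$, we may assume $P=1$ and $\|Y\|\le1$. Put $W=1+X_0^2$ and $T=W^{-1/2}|X_0+iY|^2W^{-1/2}$. We have
$$|X_0+iY|^2=X_0^2+Y^2+i[X_0,Y],\qquad \tau(W^{-1}[X_0,Y])=0.$$
Hence
$$2\log\frac{\Delta(X_0+iY)}{\Delta(X_0+i)}=\tau(\log T)\le\tau(T-1)=\tau\big(W^{-1}(Y^2-1)\big)\le0.\qquad\square$$

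### 2.2. The phase measure

Fix a self-adjoint $X$ and a positive invertible $P$, and put $D=X+iP$. The spectrum of $D$ lies in the open upper half-plane, so $1-zD$ is invertible for $\operatorname{Im}z\ge0$. Define $F$, holomorphic near the closed upper half-plane, by
$$F(0)=0,\qquad F'(z)=-\tau\big(D(1-zD)^{-1}\big).$$
Then $\operatorname{Re}F(z)=\log\Delta(1-zD)$. For matrices and real $t\neq0$, the number $e^{2i\operatorname{Im}F(t)}$ is the determinant of the characteristic function of $D$ at $1/t$.

Define a positive measure $\nu=\nu_{X,P}$ on $\mathbb R$ by
$$\int f\,d\nu=\int_{\mathbb R}\tau f(X+yP)\,\frac{dy}{\pi(1+y^2)}.\tag{2}$$
It has mass $\tau(1)$ and integrates $\log(1+|x|)$. We claim that, with the principal logarithm,
$$F(z)=\int\operatorname{Log}(1-zx)\,d\nu(x),\qquad\operatorname{Im}z>0.\tag{3}$$

Indeed, if $\operatorname{Im}y\ge0$, then the imaginary part of $z^{-1}-X-yP$ is at most $\operatorname{Im}z^{-1}<0$. So $y\mapsto\tau\big((z^{-1}-X-yP)^{-1}\big)$ is bounded and holomorphic on the closed upper half-plane. The Poisson formula at $y=i$ gives
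$$\tau\big((1-zD)^{-1}\big)=\int(1-zx)^{-1}d\nu(x).$$
Thus the two sides of (3) have the same derivative. Both tend to $0$ as $z\to0$ along the imaginary axis, which proves (3).

Now set
$$V(x)=-\int_0^\pi\operatorname{Arg}(1-xe^{i\theta})\cos\theta\,d\theta,\qquad x\in\mathbb R .$$
This function is continuous, and the substitution $\theta\mapsto\pi-\theta$ shows that it is even. Expanding the logarithm gives
$$V(x)=\sum_{m\ge1}\frac{2x^{2m}}{4m^2-1}\quad(|x|\le1),\qquad V(0)=0,\quad V(1)=1 .$$
For $x>1$ we have $\operatorname{Arg}(1-xe^{i\theta})=\theta-\pi-\operatorname{Arg}(1-x^{-1}e^{i\theta})$. Therefore
$$V(x)+V(1/x)=2.\tag{4}$$
In particular, $V$ is bounded and increasing on $[0,\infty)$.

**Lemma 3.** *We have*
$$\int V\,d\nu=\frac\pi2\tau(P)-\frac12\int_0^1\log\Delta(1-t^2D^2)\,(1+t^{-2})\,dt .$$

*Proof.* Integrate $F(z)(1+z^{-2})$ around the upper half of the unit disc, indented above $0$. The pole at $0$ is at most simple, with residue $-\tau(D)$. On the unit circle, $(1+z^{-2})\,dz=2i\cos\theta\,d\theta$. Hence
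$$\int_0^1\big(F(t)+F(-t)\big)(1+t^{-2})\,dt+i\pi\tau(D)+2i\int_0^\pi F(e^{i\theta})\cos\theta\,d\theta=0 .$$
Take real parts. The second term gives $-\pi\tau(P)$. By (3) and Fubini's theorem, the third gives $2\int V\,d\nu$. $\square$

### 2.3. Counting eigenvalues with the phase measure

**Lemma 4.** *If $R\ge0$ and $L=L^*$, then*
$$g(s)=\tau\big[\arctan(R+sL)+\arctan(R-sL)\big]$$
*is nonincreasing on $[0,\infty)$.*

*Proof.* Put $Q=1+iR$ and $C=Q^{-1}L$. The operators $Q\pm isL$ have real part $1$, so $1\pm isC$ are invertible. Since $\arctan x=\operatorname{Im}\operatorname{Log}(1+ix)$,
$$g'(s)=\operatorname{Im}\tau\big[i(Q+isL)^{-1}L-i(Q-isL)^{-1}L\big]=2s\operatorname{Im}\tau\big[C^2(1+s^2C^2)^{-1}\big].$$

Let $\lambda=\alpha+i\beta$ with $\alpha\beta>0$. The imaginary part of $\lambda Q-L$ is $\beta+\alpha R$, which is definite and invertible. So $\lambda$ is not in the spectrum of $C$.

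Hence the spectrum of $C^2$ lies in the closed lower half-plane. The same holds for $C^2(1+s^2C^2)^{-1}$, because $w\mapsto w/(1+s^2w)$ preserves the sign of $\operatorname{Im}w$. The trace of this operator therefore has nonpositive imaginary part. $\square$

**Lemma 5.** $\displaystyle n(X)\le\int V\,d\nu_{X,P}$.

*Proof.* **Step 1: reduction to a symmetry.** Let $e=1_{[1,\infty)}(|X|)$, which we may assume nonzero, and let $c=|X|^{-1/2}e$. Then $\|c\|\le1$. In the algebra $e\mathcal Me$, the element $J=cXc$ is a self-adjoint unitary, and $cPc$ is positive and invertible. For real $y$,
$$\tau V(J+y\,cPc)\le\tau V(X+yP).$$
By (2), it suffices to treat the case $X=J$, $J^2=1$, and to prove $\int V\,d\nu\ge\tau(1)$.

**Step 2: the distribution of $\nu$.** Put $L=P^{1/2}JP^{1/2}$ and
$$m(z)=zP^{1/2}(1-zJ)^{-1}P^{1/2}=\frac{zP+z^2L}{1-z^2}.$$
This is a Cayley transform of the characteristic function of $D$. For $\operatorname{Im}z>0$ we have $\operatorname{Im}m(z)\ge0$, so $\operatorname{Re}(1-im(z))\ge1$. Also
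$$1-zD=(1-zJ)\,P^{-1/2}\big(1-im(z)\big)P^{1/2}.$$
Comparing derivatives, and limits at $0$, gives
$$F(z)=\tau\operatorname{Log}(1-zJ)+\tau\operatorname{Log}(1-im(z)).\tag{5}$$

Let $t>0$, $t\ne1$, and suppose that $\pm1/t$ are not atoms of $\nu$. Compute $\operatorname{Im}[F(-t)-F(t)]$ as a boundary value, once from (3) and once from (5). This gives
$$\pi\,\nu(|x|>1/t)=\pi\tau(1)1_{\{t>1\}}+\tau\big[\arctan m(t)-\arctan m(-t)\big].$$

Let $0<\rho<1$, and let $g$ be the function of Lemma 4 with $R=\rho P/(1-\rho^2)$. Taking $t=\rho$ and $t=1/\rho$, we obtain, for all but countably many $\rho$,
$$\pi\,\nu(|x|>1/\rho)=g\Big(\frac{\rho^2}{1-\rho^2}\Big),\qquad \pi\,\nu(|x|<\rho)=g\Big(\frac1{1-\rho^2}\Big).$$
By Lemma 4, $\nu(|x|>1/\rho)\ge\nu(|x|<\rho)$ for these $\rho$.

**Step 3.** By (4) and Fubini's theorem,
$$\int(V-1)\,d\nu=\int_0^1V'(\rho)\big[\nu(|x|>1/\rho)-\nu(|x|<\rho)\big]\,d\rho\ge0.\qquad\square$$

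*Proof of Theorem 1.* Take $P=|Y|+\varepsilon$. Lemma 2 with $X_0=X\pm1/t$ gives $\Delta(1-t^2A^2)\le\Delta(1-t^2D^2)$. Lemmas 3 and 5 then give (1) with $\tau(P)$ in place of $\|Y\|_1$. Let $\varepsilon\to0$. $\square$

**Corollary 6.** *Let $G,H\in\mathcal M$ satisfy $\Delta(1+tGH)\,\Delta(1+tHG)\ge1$ for all $t>0$. Then*
$$\|G-H^*\|_{1,\infty}\le\frac\pi2\|G+H^*\|_1 .$$

*Proof.* In $M_2(\mathcal M)$, with trace $\operatorname{tr}\otimes\tau$, put
$$\mathbf A=2\begin{pmatrix}0&G\\-H&0\end{pmatrix},\qquad\text{so that}\quad\mathbf A^2=-4\,(GH\oplus HG).\tag{6}$$
The integral in (1) is nonnegative. Moreover,
$$n(\operatorname{Re}\mathbf A)=2n(G-H^*),\qquad \|\operatorname{Im}\mathbf A\|_1=2\|G+H^*\|_1.$$
Thus $n(G-H^*)\le\frac\pi2\|G+H^*\|_1$. Apply this to $(G/\lambda,H/\lambda)$ for every $\lambda>0$. $\square$

## 3. The upper bounds in Theorem A

**Volterra operators.** Let $A=X+iY$ be Volterra with $Y\in S_1$. A Volterra operator with imaginary part in $S_2$ belongs to $S_2$; this is the case $p=2$ of Matsaev's theorem (see [MS]). Choose finite-rank projections $p_j$ such that $A_j=p_jAp_j\to A$ in $S_2$. Then $A_j^2\to A^2$ in $S_1$. Since $A^2$ has no nonzero eigenvalues,
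$$f_j(w):=\det(1-wA_j^2)\longrightarrow\det(1-wA^2)=1$$
uniformly on $|w|\le1$.

As $f_j(0)=1$, the Schwarz lemma gives $|f_j(w)-1|\le\delta_j|w|$ with $\delta_j\to0$. Hence the integral in (1) for $A_j$ tends to $0$. Also $\|\operatorname{Im}A_j\|_1\le\|Y\|_1$.

If $s_k(X)>1$, then $n(\operatorname{Re}A_j)\ge k$ for large $j$. So (1) gives $k\le\frac\pi2\|Y\|_1$. Scaling proves part (1).

**The Hilbert transform.** We use Jensen's inequality for subdiagonal algebras [Ar, La]:
$$\Delta(x)\ge\Delta(\Phi(x))\qquad(x\in\mathcal A).$$
For $u=a+d+b^*$, put $G=a+d/2$ and $H=b+d^*/2$. Then $G+H^*=u$ and $G-H^*=i\tilde u$. Since $\Phi(GH)=dd^*/4$ and $\Phi(HG)=d^*d/4$ are positive, Corollary 6 applies.

The space $\mathcal A+\mathcal A^*$ is dense in $L_1$. Generalized singular values are lower semicontinuous under convergence in measure [FK, Lemma 3.4]. This proves part (2).

**The absolute value.** Write $A=A_+-A_-$ and $B=B_+-B_-$.

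**Lemma 7.** *For Hermitian matrices $A,B$, put $G=A_+-B_+$ and $H=B_--A_-$. Then $G+H=A-B$ and $G-H=|A|-|B|$. All eigenvalues of $GH$ lie in $[0,\infty)$.*

*Proof.* The two identities are immediate. Since $A_+A_-=B_+B_-=0$, we have $GH=A_+B_-+B_+A_-$ and
$$1-zGH=(1-zA_+B_-)(1-zB_+A_-).$$
A product of two positive matrices has nonnegative spectrum. $\square$

Thus $\det(1+tGH)=\det(1+tHG)\ge1$ for $t>0$. Corollary 6 proves part (3) for matrices.

For bounded $A,B$, compress by finite-rank projections $p\uparrow1$. This does not increase $\|A-B\|_1$, and $|pAp|-|pBp|\to|A|-|B|$ strongly. The quantity
$$s_k(x)=\sup_{\dim E=k}\ \inf_{v\in E,\ \|v\|=1}\|xv\|$$
is strongly lower semicontinuous, so the inequality passes to the limit.

## 4. Sharpness in Theorem A

**Volterra operators.** Let $S=c+is$ be the $n\times n$ nilpotent Jordan block, with $c,s$ Hermitian. The matrix
$$N=\begin{pmatrix}S&S-S^*\\0&-S^*\end{pmatrix}$$
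is block triangular with nilpotent diagonal blocks, so it is nilpotent. Its real and imaginary parts are
$$X=\begin{pmatrix}c&is\\-is&-c\end{pmatrix},\qquad Y=\begin{pmatrix}s&s\\s&s\end{pmatrix}.$$
Conjugation by $\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}$ turns them into
$$\begin{pmatrix}0&S^*\\S&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}2s&0\\0&0\end{pmatrix}.$$
So $|X|$ is a projection of rank $2n-2$. The eigenvalues of $s$ are $\cos\frac{j\pi}{n+1}$ for $1\le j\le n$. Therefore
$$\frac{\|X\|_{1,\infty}}{\|Y\|_1}=\frac{n-1}{\sum_{j=1}^n\big|\cos\frac{j\pi}{n+1}\big|}\longrightarrow\frac\pi2 .\tag{7}$$
For $n=3$ the ratio is already $\sqrt2>K_D$.

**The Hilbert transform.** Choose an orthonormal basis in which $N$ is strictly upper triangular. The matrix polynomial
$$f(\zeta)=(N_{jk}\zeta^{k-j})_{j,k}$$
vanishes at $0$ and is unitarily equivalent to $N$ at every point of $\mathbb T$. For $u=\operatorname{Im}f$ we have $\tilde u=-\operatorname{Re}f$. So $\|\tilde u\|_{1,\infty}/\|u\|_1$ equals the ratio in (7). In particular, Davis's constant fails for $6\times6$ Hermitian matrix functions.

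**The absolute value.** We use the standard lacunary-diagonal argument (compare [Da]). Given a square matrix $Z$ and $q>1$, put $\alpha_j=q^{-2j}$, $\beta_k=q^{-2k-1}$ and
$$B=\operatorname{diag}(\alpha_j)\oplus\operatorname{diag}(-\beta_k),\qquad A=B+\varepsilon\widehat Z,\qquad\widehat Z=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}.$$
The function $x_+$ is smooth near the spectrum of $B$. The derivative of the corresponding matrix function at $B$ multiplies $Z_{jk}$ by the divided difference $\alpha_j/(\alpha_j+\beta_k)$. This tends to $1_{\{j\le k\}}$ as $q\to\infty$. Letting first $\varepsilon\to0$ and then $q\to\infty$, we get
$$\frac{A_+-B_+}{\varepsilon}\to\widehat{\mathcal TZ},\qquad\frac{|A|-|B|}{\varepsilon}\to2\widehat{\mathcal TZ}-\widehat Z.\tag{8}$$

If $X+iY$ is strictly upper triangular, then $2\mathcal TY-Y=-iX$. Passing from $Z$ to $\widehat Z$ doubles the multiplicity of each singular value. Taking $Z=Y$ in (8) therefore recovers the ratio (7). Theorem A is proved. $\square$

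## 5. Proof of Theorem B

### 5.1. The constant 1

We use Arveson's factorization theorem [Ar]: every positive invertible $W\in\mathcal M$ equals $OO^*$ for some $O$ with $O,O^{-1}\in\mathcal A$. For triangular matrices this is the Cholesky factorization.

**Proposition 8.** *Let $G,H\in\mathcal A$ with $\Phi(GH)\ge0$. For $1\le p\le2$,*
$$\tau\min(GG^*,1)\le\|G+H^*\|_p^p .$$

*Proof.* Put
$$E=(1-GG^*)_+,\qquad W=GG^*+E=\max(GG^*,1),\qquad \mu=\tau\min(GG^*,1)=\tau(1-E).$$
Factor $W=OO^*$. Multiplying $O$ on the right by a unitary in $\mathcal A\cap\mathcal A^*$, we may assume $\Phi(O)\ge0$.

Since $W\ge1$, we have $\|O^{-1}\|\le1$. Hence $\Phi(O)^{-1}=\Phi(O^{-1})$ is a contraction, and so $\Phi(O)\ge1$.

Let $K=O^{-1}G$. Then $\|K\|\le1$ and $\tau(K^*K)=\tau(W^{-1}GG^*)=\mu$. Moreover,
$$\operatorname{Re}\tau(KG^*)=\operatorname{Re}\tau\big(O^*-O^{-1}E\big)\ge\tau(1)-\tau(E)=\mu,$$
$$\tau(KH)=\tau\big(\Phi(O)^{-1}\Phi(GH)\big)\ge0 .$$
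The conjugate exponent $p'$ is at least $2$, so $\|K\|_{p'}\le\mu^{1/p'}$. By Hölder's inequality,
$$\mu\le\operatorname{Re}\tau\big(K(G+H^*)^*\big)\le\mu^{1/p'}\|G+H^*\|_p.\qquad\square$$

Since $n(G)\le\tau\min(GG^*,1)$, part (1) follows by taking $G=a+d$ and $H=b$, and then using scaling and density as in §3. Equality holds for $u=1$ and $\lambda=1$. In particular,
$$k\,s_k(\mathcal TZ)\le\|Z\|_1\tag{9}$$
for every matrix $Z$.

For part (3), take $G,H$ from Lemma 7. There are unitaries $U_1,U_2$ such that
$$G'=U_1^*GU_2,\qquad H'=U_2^*HU_1\tag{10}$$
are both upper triangular. Indeed, for any pair with $G$ invertible, choose $U_1$ to triangularize $GH$, and then choose $U_2$ to make $G'$ triangular. Then $H'=G'^{-1}(U_1^*GHU_1)$ is triangular too. The general case follows by compactness of the unitary group.

The diagonal entries of $G'H'$ are the eigenvalues of $GH$, so they are nonnegative. Also
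$$G'+H'^*=U_1^*(A-B)U_2.$$
Proposition 8 now gives part (3) for matrices, and the limiting argument of §3 gives the general case. Equality holds when $B=0$ and $A$ is a finite-rank projection.

### 5.2. The rank refinement, by a Cauchy problem

Passing to finite corners does not increase the rank or the trace norm. So let $Z$ be an $n\times n$ matrix of rank at most $r<\infty$, and put $G=\mathcal TZ$. By (9) and scaling, it suffices to prove
$$s_k(G)>1\quad\Longrightarrow\quad 2k-r\le\|Z\|_1 .$$
Let $G_j$ be the upper left $j\times j$ corner of $G$. After multiplying $Z$ by a number slightly smaller than 1, we may assume that 1 is not a singular value of any $G_j$.

By the singular value decomposition, $Z_{ij}=a_i^*b_j$ with $a_i,b_j\in\mathbb C^r$ and
$$\sum_i|a_i|^2=\sum_j|b_j|^2=\|Z\|_1 .$$
Let $C_j$ be the $j\times r$ matrix with rows $a_1^*,\dots,a_j^*$. Put $Q_j=G_jG_j^*$, so that
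$$Q_j=(Q_{j-1}\oplus0)+C_jb_jb_j^*C_j^* .$$
Move the resolvent to the coefficient space $\mathbb C^r$ by setting
$$R_j=C_j^*(1-Q_j)^{-1}C_j,\qquad R_0=0 .$$

We join $(Q_{j-1},R_{j-1})$ to $(Q_j,R_j)$ in two stages, each parametrized by $t\in[0,1]$.

*First stage.* Keep $Q=Q_{j-1}\oplus0$, and let $R(t)=R_{j-1}+t\,a_ja_j^*$. The endpoint is $R^-=C_j^*(1-Q)^{-1}C_j$.

*Second stage.* Let
$$Q(t)=(Q_{j-1}\oplus0)+t\,C_jb_jb_j^*C_j^*,\qquad R(t)=C_j^*(1-Q(t))^{-1}C_j.$$
Then $R$ solves the Riccati equation $R'=Rb_jb_j^*R$. Explicitly,
$$R(t)=R^-+\frac{t}{1-t\kappa}\,ww^*,\qquad w=R^-b_j,\quad\kappa=b_j^*R^-b_j .$$
The matrix $1-Q(t)$ is singular exactly when $t\kappa=1$.

Define
$$\varphi(x)=\int_0^x\min(1,y^{-2})\,dy,\qquad\text{so that}\quad\varphi(\pm\infty)=\pm2 .$$
Let $N(Q)$ be the number of eigenvalues of $Q$ greater than 1, and put
$$\mathcal E=4N(Q)+\operatorname{tr}\varphi(R).$$
Away from a singular time, $N(Q)$ is locally constant. In the first and second stages respectively,
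$$\mathcal E'=a_j^*\varphi'(R)a_j\le|a_j|^2,\qquad\mathcal E'=b_j^*R^2\varphi'(R)b_j\le|b_j|^2 .$$

Suppose that a singular time $t_0=1/\kappa\in(0,1)$ occurs. Then $w\ne0$. As $t$ passes $t_0$, one eigenvalue of $R(t)$ tends to $+\infty$ and returns from $-\infty$. The others converge from both sides to the eigenvalues of the compression of $R^-$ to $w^\perp$. So $\operatorname{tr}\varphi(R)$ drops by 4. Meanwhile $N(Q)$ increases by at most 1, because the perturbation has rank one. Hence $\mathcal E$ has no upward jump.

Initially $\mathcal E=0$. Summing over all stages gives
$$4k-2r\le4N(Q_n)+\operatorname{tr}\varphi(R_n)\le\sum_j\big(|a_j|^2+|b_j|^2\big)=2\|Z\|_1 .$$
This proves the inequality in part (2).

**Equality.** For $r=1$, take $Z=ab^*$ with
$$a=(1,\sqrt2,\dots,\sqrt2)^T,\qquad b=(\sqrt2,\dots,\sqrt2,1)^T\quad\text{in }\mathbb C^k .$$
Then $\|Z\|_1=2k-1$. Given $x\in\mathbb C^k$, put $y_j=x_j/a_j$. Inverting the triangular matrix gives
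$$\|(\mathcal TZ)^{-1}x\|^2=\frac12\sum_{j<k}|y_j-y_{j+1}|^2+|y_k|^2\le|y_1|^2+2\sum_{j\ge2}|y_j|^2=\|x\|^2 .$$
So $s_k(\mathcal TZ)\ge1$.

For general $r$, take a direct sum of $\min(k,r)$ such matrices, with sizes adding up to $k$. Its trace norm is $2k-\min(k,r)=\max(k,2k-r)$, and $s_k(\mathcal TZ)\ge1$. Theorem B is proved. $\square$

## 6. Proof of Corollary C

We use two results of Long [Lo], valid for $1<p<\infty$.

* **(L1)** If a matrix $T$ has purely imaginary spectrum, then $\|\operatorname{Re}T\|_p\le\cot(\pi/2p^*)\|\operatorname{Im}T\|_p$. The constant is optimal among nilpotent matrices [Lo, §1.4].
* **(L2)** The supremum over $n$ of the norm of $\mathcal T$ on $n\times n$ matrices, in the $S_p$ norm, is $1/\sin(\pi/p)$ [Lo, §1.1].

As in §3, it suffices to consider matrices $A,B$. Take $G,H$ from Lemma 7. The matrix $\mathbf A$ in (6) has purely imaginary spectrum, so (L1) gives the first inequality.

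For the second, use (10) and put $Z=G'+H'^*$. Since $G'_{jj}H'_{jj}\ge0$, we have $G'_{jj}=\kappa_jZ_{jj}$ for some $\kappa_j\in[0,1]$. Thus $G'$ is obtained from $Z$ by the Schur multiplier that equals 1 above the diagonal, $\kappa_j$ on it, and 0 below it.

By convexity, it suffices to bound this multiplier when every $\kappa_j$ is 0 or 1. Its symbol is then $1_{\{2j\le2k-1+\kappa_k\}}$, which is a submatrix of the symbol of $\mathcal T$ in dimension $2n$. So (L2) gives the second inequality.

Optimality of both constants follows from (8) and the optimality in (L1) and (L2). $\square$

## References

* [AP] A. Aleksandrov, V. Peller, *Triangular projection on $S_p$, $0<p<1$, and related inequalities*, arXiv:2207.02975.
* [Ar] W. Arveson, *Analyticity in operator algebras*, Amer. J. Math. 89 (1967).
* [CPSZ] M. Caspers, D. Potapov, F. Sukochev, D. Zanin, *Weak type estimates for the absolute value mapping*, arXiv:1309.3378.
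* [Da] E. B. Davies, *Lipschitz continuity of functions of operators in the Schatten classes*, J. London Math. Soc. 37 (1988).
* [Dv] B. Davis, *On the weak type (1,1) inequality for conjugate functions*, Proc. Amer. Math. Soc. 44 (1974).
* [FK] T. Fack, H. Kosaki, *Generalized $s$-numbers of $\tau$-measurable operators*, Pacific J. Math. 123 (1986).
* [FuK] B. Fuglede, R. Kadison, *Determinant theory in finite factors*, Ann. of Math. 55 (1952).
* [GK] I. Gohberg, M. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc., 1969.
* [KV] S. Kupin, V. Vasyunin, *Criteria for similarity of a dissipative integral operator to a normal operator*, arXiv preprint, 2001.
* [La] L. Labuschagne, *A noncommutative Szegő theorem for subdiagonal subalgebras of von Neumann algebras*, Proc. Amer. Math. Soc. 133 (2005).
* [Lo] Z. Long, *Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections*, arXiv:2610.10158.
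* [MS] V. Matsaev, M. Sodin, *Entire functions and compact operators with $S_p$-imaginary component*, arXiv:math/0007012.
* [Os] A. Osękowski, *Sharp weak type inequalities for Hilbert transform and Riesz projection*, Israel J. Math. 192 (2012).
* [Ra] N. Randrianantoanina, *Hilbert transform associated with finite maximal subdiagonal algebras*, arXiv:math/9702215.
* [To] B. Tomaszewski, *The best constant in a weak-type $H^1$-inequality*, Complex Variables 4 (1984).
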